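\documentclass[a4paper,12pt]{amsproc}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\al}{\mathcal{A}}
\newcommand{\ts}{\mathsf{t}}
\newcommand{\hW}{\widehat{W}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{False theta functions and the asymptotic dimension of
irreducible modules over affine Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every irreducible highest weight module of non-critical level
over an affine Lie algebra has an asymptotic dimension, as conjectured by Kac
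and Wakimoto in 1988. At positive rational shifted level, we express its
asymptotic weight and growth through the nilpotent orbits attached to
Kazhdan--Lusztig cells.
\end{abstract}

\section{Introduction}

Kac and Wakimoto \cite{KW88} proposed to measure the size of a positive energy
representation, with energy operator $\mathcal H$, by the behavior
\begin{equation}\label{eq:AD}
 \tr e^{-2\pi\beta\mathcal H}\sim
 \mathbf A\,\beta^{\mathbf w/2}e^{\pi\mathbf g/12\beta}\qquad(\beta\to0+).
\end{equation}
They called $(\mathbf A,\mathbf w,\mathbf g)$ the asymptotic dimension, and
conjectured that it exists for irreducible modules over affine Lie algebras.
The triple has become a standard invariant of vertex algebras, and is used, for
instance, to detect collapsing levels of $W$-algebras \cite{AvEM}. Its existence
follows from modularity for integrable modules \cite{KP}, for admissible modules
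\cite{KW88}, and for ordinary modules over quasi-lisse vertex algebras
\cite{AK,AvEM}. Closed character formulas are also known for modules attached to
the subregular cell \cite{KW18,BKK}. A general character, however, is not
modular. It is an infinite alternating sum whose coefficients are values of
inverse Kazhdan--Lusztig polynomials, and it can be exponentially smaller than
its terms. To our knowledge, the conjecture has remained open in this
generality, even for the simple affine vertex algebras.

We prove the conjecture at every non-critical level, for all affine types and all
positive energy gradings (Theorem \ref{thm:main}). At positive rational shifted
level we also determine $\mathbf w$ and $\mathbf g$. For example, let the algebra
be the untwisted affinization of $\bar{\mathfrak g}$, and let the highest weight
be integral of level $k>-h^\vee$. Then
\[
 \mathbf w=\dim F,\qquad
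 \mathbf g=\dim\bar{\mathfrak g}-\frac{3|h|^2}{k+h^\vee},
\]
where $(e,h,f)$ is the $\mathfrak{sl}_2$-triple attached to the cell of the
module and $F$ is its centralizer. The critical level is not treated here.

Our computation of the growth parallels the work of Matsusaka--Terashima \cite{MT} on quantum
invariants of Seifert manifolds. Building on Bringmann--Nazaroglu \cite{BN}, they
express false theta functions as integrals of ordinary theta functions with
polynomial weights, and obtain asymptotics from the $S$-transformation. We regard
the numerator of a character as a false theta function of higher rank. Up to a
negligible term, we write it as a superposition of ordinary matrix-valued theta
functions, whose $S$-transformation gives the growth. The superposition comes
from the results of Lusztig \cite{L2,L4} and Bezrukavnikov--Ostrik \cite{BO} on
cells. The new point is that all the numerators together form a positive
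convolution semigroup, and this prevents the leading term from cancelling.
Perron--Frobenius theory was applied to finite cells in \cite{KM}. Our local limit
argument follows the perturbation method for Markov chains \cite{GH}, and random
walks on duals of compact groups appear in \cite{Bi}.

Section \ref{sec:char} recalls the character formula. Section \ref{sec:ftf}
introduces the false and ordinary theta functions, and Section \ref{sec:dec}
expresses the former through the latter. The asymptotic formulas are proved in
Section \ref{sec:main}, which ends with examples.

\section{Characters of affine Lie algebras}\label{sec:char}

Let $\mathfrak g$ be an affine Lie algebra, twisted or not, with simple roots
$\alpha_0,\dots,\alpha_n$, null root $\delta$, Weyl vector $\rho$ and invariant
form $(\cdot|\cdot)$. Let $L(\Lambda)$ be the irreducible module of highest
weight $\Lambda$, and put $\kappa=(\Lambda+\rho|\delta)$. We always assume
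$\kappa\ne0$. In the untwisted case, with the usual normalization,
$\kappa=k+h^\vee$.

The real weights $b$ with $(b|\delta)=1$, taken modulo $\mathbb R\delta$, form a
Euclidean affine space $E$ of dimension $n$. The Weyl group acts on $E$ as an
affine reflection group, with fundamental alcove $\{b:(\alpha_i|b)>0\text{ for all }i\}$.

\begin{defi}
Let $b$ lie in the closed fundamental alcove, and give the weight space
$L(\Lambda)_{\Lambda-\alpha}$ the energy $(\alpha|b)$. We call $b$ a
\emph{positive energy grading} if every energy level is finite-dimensional, that
is, if $(\Lambda|\alpha_i^\vee)\in\mathbb Z_{\ge0}$ whenever $(\alpha_i|b)=0$. We
then put
\[
 Z_\Lambda(\beta,b)=\sum_\alpha\dim L(\Lambda)_{\Lambda-\alpha}\,
 e^{-2\pi\beta(\alpha|b)}\qquad(\beta>0).
\]
\end{defi}

In the untwisted case, $b=\Lambda_0$ is the grading by the Sugawara operator $L_0$.

Let $W(\Lambda)$ be the integral Weyl group, a Coxeter group with length
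function $\ell$. Let $P_{y,x}$ be its Kazhdan--Lusztig polynomials, and define
$Q_{x,y}$ by $\sum_y(-1)^{\ell(y)-\ell(x)}Q_{x,y}P_{y,z}=\delta_{x,z}$.

\begin{thm}[Kashiwara--Tanisaki \cite{KT}]\label{thm:KT}
There are $x\in W(\Lambda)$ and a weight $\nu$ with $x\nu=\Lambda+\rho$ such that
\[
 e^\rho\prod_{\alpha>0}(1-e^{-\alpha})^{\operatorname{mult}\alpha}
 \operatorname{ch}L(\Lambda)=\sum_{y\in W(\Lambda)}f(y)e^{y\nu}.
\]
If $\kappa\notin\mathbb Q_{>0}$, the function $f$ has finite support. If
$\kappa\in\mathbb Q_{>0}$, we may take $\nu$ dominant for the positive integral
roots, $x$ the longest element with $x\nu=\Lambda+\rho$, and
$f(y)=(-1)^{\ell(y)-\ell(x)}Q_{x,y}(1)$.
\end{thm}

Put $R(\beta,b)=\prod_{\alpha>0}(1-e^{-2\pi\beta(\alpha|b)})^{\operatorname{mult}\alpha}$.
Suppose that $\kappa\in\mathbb Q_{>0}$, and let $a\in E$ be the real part of
$\nu/\kappa$. The imaginary part is fixed by $W(\Lambda)$, so
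$(x\nu-y\nu|b)=\frac\kappa2(|b-ya|^2-|b-xa|^2)$. Hence, for $b$ in the open alcove,
\begin{equation}\label{eq:num}
 R(\beta,b)Z_\Lambda(\beta,b)
 =e^{\pi|b-xa|^2/t}\sum_{y\in W(\Lambda)}f(y)e^{-\pi|b-ya|^2/t},
 \qquad t=\frac1{\kappa\beta}.
\end{equation}
In this case $W(\Lambda)$ is a product, possibly empty, of irreducible affine
reflection groups. We study one factor at a time.

\section{False theta functions}\label{sec:ftf}

Until Section \ref{sec:KW} we use the following notation. Let $G$ be a simply
connected simple complex group with Weyl group $W_0$, weight lattice $X$ and root
lattice $X_0$. Let $E=X\otimes\mathbb R$ and $n=\dim E$. We fix an invariant inner
product, and use it to identify $E$ with the real span of the coroots. Every
irreducible affine reflection group has the form $W=W_0\ltimes X_0$. Let $\al$ be
its open fundamental alcove. We write $\hW=W_0\ltimes X=W\rtimes\Gamma$, where
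$\Gamma$ is the stabilizer of $\al$, and we put $\be(z)=e^{2\pi\sqrt{-1}z}$.

\subsection{A positive semigroup}

The Kazhdan--Lusztig basis of $\mathbb C\hW$ consists of the elements
$C_{x\omega}=\sum_yP_{y,x}(1)\,y\omega$ for $x\in W$ and $\omega\in\Gamma$. Its
structure constants, defined by $C_xC_y=\sum_zH_{x,y}^zC_z$, are non-negative
integers \cite[Ch.~15]{L03}.

We call $\varpi:\hW\to[1,\infty)$ a \emph{size function} if
$\sum_zH_{x,y}^z\varpi(z)\le\varpi(x)\varpi(y)$. An example is the sum
$\varpi_0(x)$ of the coefficients of $C_x$. The norm
$\|\sum\xi_xC_x\|=\sum|\xi_x|\varpi(x)$ is then submultiplicative. In particular
$\|y\|\le C^{\ell(y)+1}$ for $y\in\hW$. Since $\ell(y)=O(1+|y\cdot0|)$, the series
below and all their derivatives converge locally uniformly in the completion of
$\mathbb C\hW$, for any size function.

\begin{defi}
Let $p_t(z)=t^{-n/2}e^{-\pi|z|^2/t}$. For $t>0$ and $a,b\in E$, we define $k_t$ and
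the \emph{false theta functions} $u_x$ by
\[
 k_t(b,a)=\frac1{|\Gamma|}\sum_{y\in\hW}p_t(b-ya)\,y
 =\sum_{x\in\hW}u_x(t;b,a)\,C_x.
\]
\end{defi}

For $x\in W$ and $\omega\in\Gamma$, we have $u_{x\omega}(t;b,a)=u_x(t;b,\omega a)$ and
\begin{equation}\label{eq:ux}
 u_x(t;b,a)=\frac1{|\Gamma|}\sum_{y\in W}
 (-1)^{\ell(y)-\ell(x)}Q_{x,y}(1)\,p_t(b-ya).
\end{equation}
For kernels on $\bar\al\times\bar\al$, we write
$(k*k')(b,a)=\int_\al k(b,a')k'(a',a)\,da'$. Let $\flat$ be the linear
anti-automorphism $y\mapsto y^{-1}$. It sends $C_x$ to $C_{x^{-1}}$.

\begin{lem}\label{lem:pos}
We have $k_t*k_{t'}=k_{t+t'}$ and $k_t(b,a)^\flat=k_t(a,b)$. Moreover,
$u_x(t;b,a)$ is non-negative for $a,b\in\bar\al$, and positive for $a,b\in\al$.
\end{lem}

\begin{proof}
The first identity follows from $p_{t+t'}(z)=\int_Ep_t(z-z')p_{t'}(z')\,dz'$,
since the sets $y\al$, $y\in\hW$, cover $E$ exactly $|\Gamma|$ times up to a null
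set. The second is clear.

For positivity we may assume $x\in W$. Realize $W$ as the Weyl group of an affine
Lie algebra; rescaling the metric only rescales $t$. As $\nu$ runs over the regular
dominant integral weights, the points $a=\nu/(\nu|\delta)$ form a dense subset
$S\subset\al$. By \eqref{eq:num} and \eqref{eq:ux}, $u_x(t;b,a)>0$ for $a\in S$,
$b\in\al$ and $t>0$. Continuity gives non-negativity. Hence
\[
 u_x(2t;b,a)\ge\int_\al u_x(t;b,a')\,u_1(t;a',a)\,da'.
\]
Since $u_1(t;a',a)=u_1(t;a,a')$, the continuous integrand is positive at the points
$a'\in S$ whenever $a,b\in\al$.
\end{proof}

\subsection{Ordinary theta functions}

Let $(\theta,M)$ be a finite-dimensional representation of $\hW$ on which $X$ has
eigenvalues of absolute value $1$. For $m\in E$, let $M_m$ be the generalized weight
space for the character $\gamma\mapsto\be((m|\gamma))$ of $X$, and let $\Pi_m$ be the
projection onto it. On $M_m$ we have $\theta(\gamma)=\be((m+\mathsf N|\gamma))$, where
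$\mathsf N$ is a vector of commuting nilpotent operators. Thus $\theta(k_t)$ is a
matrix of ordinary theta functions with polynomial weights. The following
$S$-transformation is the matrix form of the one used in \cite[Section 3.1]{MT}.

\begin{prop}\label{prop:S}
We have
\[
 \theta(k_t(b,a))=\frac1{|\Gamma|\operatorname{vol}(E/X)}\sum_{w\in W_0}\sum_{m\in E}
 e^{-\pi t(m+\mathsf N|m+\mathsf N)}\,\be((m+\mathsf N|b-wa))\,\Pi_m\theta(w).
\]
The non-zero eigenvalues of the operator on $L^2(\al;M)$ with this kernel are the
numbers $e^{-\pi t|m|^2}$ for which $M_m$ contains a non-zero vector fixed by the
stabilizer $W_m\subset W_0$ of $m$.
\end{prop}

\begin{proof}
For any complex vector $m$, Poisson summation gives
\[
 \sum_{\gamma\in X}p_t(z-\gamma)\,\be((m|\gamma))
 =\frac1{\operatorname{vol}(E/X)}\sum_{m'\in m+X^*}e^{-\pi t(m'|m')}\be((m'|z)),
\]
where $X^*$ is the dual lattice. Both sides are entire in $m$, so we may replace
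$m$ by $m+\mathsf N$. This proves the formula.

The eigenvalues, and the condition on $m$, depend only on the composition factors of
$\theta$. We may therefore assume that $\theta$ is irreducible, and then $\mathsf N=0$.
By the formula, the image of the operator consists of restrictions of series
$\sum_m\be((m|b))v_m$ with $v_m\in M_m$ and $v_{wm}=\theta(w)v_m$. These series are the
$\hW$-equivariant functions $E\to M$. On such a function the operator is convolution
with $p_t$ over $E$, so it multiplies $v_m$ by $e^{-\pi t|m|^2}$. The possible values
of $v_m$ are exactly the $W_m$-fixed vectors of $M_m$.
\end{proof}

\section{Decomposition of the false theta functions}\label{sec:dec}

Fix a two-sided cell $\bc\subset\hW$. Lusztig's bijection \cite{L4} attaches to it
an $\mathfrak{sl}_2$-triple $(e,h,f)$ in $\operatorname{Lie}G$, up to conjugacy. Let
$F\subset G$ be the centralizer of the triple, and let $K\subset F$ be a maximal
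compact subgroup with probability Haar measure $ds$. Put $d=\dim F$, which is also
the real dimension of $K$.

The elements $C_z$ with $z\le_{LR}\bc$ span a two-sided ideal $I$. Inequalities
between elements of based rings are meant coefficientwise, and inequalities between
matrices entrywise. We use two known theorems.

\begin{thm}[Lusztig {\cite{L2}, \cite[Ch.~18]{L03}}]\label{thm:J}
There is a ring $J$ with basis $\ts_x$, $x\in\bc$, and non-negative structure
constants, with the following properties.
\begin{enumerate}
\item Its unit is $\sum_{y\in\mathcal D}\ts_y$, for a finite set
$\mathcal D\subset\bc$ of elements with $y^2=1$.
\item The map $\ts_x\mapsto\ts_x^\flat=\ts_{x^{-1}}$ is an anti-automorphism. A product
$\ts_{x'}\ts_x$ involves a summand of the unit exactly when $x'=x^{-1}$.
\item The map $\phi(C_w)=\sum_{y\in\mathcal D,\,z\in\bc}H_{w,y}^z\ts_z$ is a unital ring
homomorphism, and $\phi(C_x)\ge\ts_x$ for $x\in\bc$.
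\item For $\xi=\sum\xi_zC_z\in I$, put $\bar\xi=\sum_{z\in\bc}\xi_z\ts_z$. Then
$\overline{\zeta\xi}=\phi(\zeta)\bar\xi$ for all $\zeta\in\mathbb C\hW$.
\end{enumerate}
\end{thm}

\begin{thm}[Bezrukavnikov--Ostrik \cite{BO}]\label{thm:BO}
There is a finite $F$-set $Y$ of centrally extended points such that $J$ is
isomorphic, as a based ring, to the convolution ring $K_F(Y\times Y)$.
\end{thm}

Here the stabilizer of each $i\in Y$ carries a central extension by
$\mathbb C^\times$, compatibly with the action of $F$. The $\ts_x$ are the irreducible
equivariant bundles on $Y\times Y$ on which the two copies of $\mathbb C^\times$ act
with weights $1$ and $-1$. The product is
$(\xi\xi')_{ii''}=\bigoplus_{i'}\xi_{ii'}\otimes\xi'_{i'i''}$.

For $s\in K$ and each $i$ in the fixed set $Y^s$, choose a lift $s_i$ of $s$ lying in
a compact subgroup of the central extension. Near $s=1$, where $Y^s=Y$, we choose the
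lifts real-analytically, with $1_i=1$. Define a matrix indexed by $Y^s$ by
\[
 \xi(s)_{ii'}=\tr\bigl((s_i,s_{i'}),\xi_{ii'}\bigr).
\]
Other lifts conjugate it by a unitary diagonal matrix.

\begin{lem}\label{lem:Four}
The map $\xi\mapsto\xi(s)$ is a ring homomorphism, and $\ts_{x^{-1}}(s)=\ts_x(s)^*$.
If $\xi\ge0$, then $|\xi(s)_{ii'}|\le\xi(1)_{ii'}$. For every $\xi$, the coefficient of
$\ts_x$ in $\xi$ is
\[
 \int_K\Tr\bigl(\xi(s)\,\ts_x(s)^*\bigr)\,ds.
\]
\end{lem}

\begin{proof}
Only the summands with $i'\in Y^s$ contribute to the trace of $s$ on
$(\xi\xi')_{ii''}$, which gives multiplicativity. By Theorem \ref{thm:J}(2),
$\ts_{x^{-1}}$ is the transposed dual of the bundle $\ts_x$. This gives the second
claim. The inequality holds because the lifts act unitarily. Finally, if $\xi$ is a
bundle, the integrand is the character of the representation
$\bigoplus_{i,i'}\operatorname{Hom}((\ts_x)_{ii'},\xi_{ii'})$ of $K$. Its invariants are
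the equivariant maps $\ts_x\to\xi$.
\end{proof}

Let $|\ts_x|\ge1$ be the sum of the entries of $\ts_x(1)$, and put
$|\sum\xi_x\ts_x|=\sum|\xi_x||\ts_x|$. This norm is submultiplicative, so
$\varpi(x)=\varpi_0(x)+|\phi(C_x)|$ is a size function. We complete both rings with
these norms. Theorem \ref{thm:J}(3),(4) and Lemma \ref{lem:Four} extend by continuity.

We write $\theta_s(\zeta)=\phi(\zeta)(s)$. This is a representation of $\hW$ on
$\mathbb C^{Y^s}$. Put
\[
 \Theta_t(s;b,a)=\theta_s(k_t(b,a)),
\]
and let $T_t(s)$ be the operator on $L^2(\al;\mathbb C^{Y^s})$ with this kernel. These
operators are compact and form a semigroup in $t$. They depend analytically on $s$ near
$1$. Indeed, $\theta_s(y)$ is a product of $\ell(y)+1$ matrices from a fixed finite list
of analytic ones, so the Gaussian series converges on a complex neighborhood.

\begin{lem}\label{lem:Xi}
There is $\Xi\in J$ with $\Xi\ge1$ such that $\Xi(s)T_t(s)=T_t(s)^*\,\Xi(s)$ for all
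$s\in K$.
\end{lem}

\begin{proof}
Put $D=\sum_{y\in\mathcal D}C_y$ and $\Xi=\phi(D)\ge1$. We have $\bar D=1$ and
$D^\flat=D$. Theorem \ref{thm:J}(4) gives $\overline{D\zeta D}=\Xi\phi(\zeta)$. Applying
$\flat$, we get $\Xi\phi(\zeta^\flat)=\phi(\zeta)^\flat\,\Xi^\flat$. The case $\zeta=1$
shows that $\Xi^\flat=\Xi$. Now take $\zeta=k_t(b,a)$, which has real coefficients, and
evaluate at $s$.
\end{proof}

Write $k_1=k^\circ+k'$, where $k^\circ=\sum_{z\in\bc}u_z(1;\cdot,\cdot)C_z$. Both kernels
are non-negative on $\bar\al\times\bar\al$. For $j\ge0$, put
$g_j=\overline{k^\circ*k'^{*j}}$, so that $g_0=\overline{k^\circ}$. Since
$\ts_z\le\phi(C_z)$, we have
\begin{equation}\label{eq:gj}
 0\le g_j\le\phi(k^\circ*k'^{*j}).
\end{equation}

\begin{thm}\label{thm:dec}
Let $x\in\bc$, $a,b\in\bar\al$, $t\ge3$ and $N=\lfloor t\rfloor-2$. Then
\[
 u_x(t;b,a)=\varepsilon+\sum_{j=0}^{N-1}\int_K\int_\al
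 \Tr\bigl(\Theta_{t-j-1}(s;b,a')\,g_j(a',a)(s)\,\ts_x(s)^*\bigr)\,da'\,ds,
\]
where $0\le\varepsilon\le|\phi(k_{t-N}*k'^{*N})(b,a)|$.
\end{thm}

\begin{proof}
Repeated use of $k_{t-j}=k_{t-j-1}*(k^\circ+k')$ gives
\[
 k_t=k_{t-N}*k'^{*N}+\sum_{j=0}^{N-1}k_{t-j-1}*k^\circ*k'^{*j}.
\]
Take the coefficient of $C_x$. The first term is non-negative and $|\phi(C_x)|\ge1$,
which gives the bound for its coefficient $\varepsilon$. The kernel $k^\circ*k'^{*j}$
takes values in the closure of $I$. So the $j$-th term contributes the coefficient of
$\ts_x$ in $\phi(k_{t-j-1})*g_j$, and Lemma \ref{lem:Four} applies.
\end{proof}

\section{Main theorems}\label{sec:main}

\subsection{Asymptotics of the false theta functions}

By Lemma \ref{lem:pos}, $\phi(k_1(b,a))\ge\sum_{x\in\bc}u_x(1;b,a)\ts_x$. Every point of
$Y\times Y$ lies in the support of some $\ts_x$, so all entries of $\Theta_1(1;b,a)$ are
positive for $a,b\in\al$. We can therefore apply Jentzsch's theorem \cite[V.6.6]{Sch} to
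$T=T_1(1)$. Its spectral radius $\varrho>0$ is an algebraically simple eigenvalue, and
the rest of its spectrum lies in a smaller disc.

The corresponding eigenfunctions $\psi$ of $T$ and $\psi'$ of $T^*$ are continuous on
$\bar\al$, and can be taken with positive entries on $\al$. We normalize them by
$\langle\psi,\psi'\rangle=1$. As $T_t(1)$ commutes with $T$, it multiplies $\psi$ by a
positive number that is continuous and multiplicative in $t$. Thus
$T_t(1)\psi=\varrho^t\psi$.

Let $|s|$ denote the distance from $s$ to $1$ in a faithful unitary representation of $K$.

\begin{lem}\label{lem:LLT}
There are $c,C>0$, $\varrho_1\in(0,\varrho)$, and a positive definite quadratic form
$\mathcal Q$ on $\operatorname{Lie}K$ such that, uniformly in $a,b\in\bar\al$:
\begin{enumerate}
\item $\|\Theta_t(s;b,a)\|\le C\varrho^te^{-ct|s|^2}$ for $s\in K$ and $t\ge2$;
\item $|\phi(k'^{*j})(b,a)|\le C\varrho_1^j$ for $j\ge1$;
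\item for each $v\in\operatorname{Lie}K$,
$\displaystyle\lim_{t\to\infty}\varrho^{-t}\Theta_t(\exp(v/\sqrt t);b,a)
=e^{-\mathcal Q(v)}\psi(b)\psi'(a)^{\mathsf T}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $V$ be the sum of the trivial representation and the chosen faithful one. Let
$[V]\in J$ be the bundle $V$ on the diagonal of $Y\times Y$, so that $[V](s)$ is the
scalar $\tr_Vs$. Put $\eta(s)=\dim V-|\tr_Vs|$. If $z_0=1,z_1,\dots$ are the eigenvalues
of $s$ on $V$, then $(\dim V)^2-|\tr_Vs|^2=\sum_{i<i'}|z_i-z_{i'}|^2$. Hence
$\eta(s)\ge c|s|^2$.

Fix a closed ball $B\subset\al$. By Lemma \ref{lem:pos}, there is $\epsilon>0$ with
$\phi(k^\circ(b,a))\ge\epsilon[V]$ for $a,b\in B$. Let $S$ be the operator whose kernel
is $\epsilon1_B(b)1_B(a)$ times the identity matrix. For $0\le\eta\le\dim V$, the operator
$T^{(\eta)}=T-\eta S$ has a non-negative kernel.

The top eigenvalue of $T^{(\eta)}$ has derivative $-\langle S\psi,\psi'\rangle<0$ at
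$\eta=0$. Perturbation theory for an isolated simple eigenvalue therefore gives
\begin{equation}\label{eq:gap}
 \|(T^{(\eta)})^j\|\le C\varrho^je^{-c\eta j}\qquad(j\ge0)
\end{equation}
for small $\eta$. The kernels decrease with $\eta$, so after reducing $c$ this holds on
all of $[0,\dim V]$.

Apply Lemma \ref{lem:Four} to the non-negative element
$\phi(k_1)-\epsilon1_B(b)1_B(a)[V]$. It shows that the absolute values of the entries of
$\Theta_1(s)$ are bounded by the corresponding entries of the kernel of $T^{(\eta(s))}$.
Likewise, $\phi(k')(1)$ is bounded by the kernel of $T^{(\dim V)}$.

An operator composed on both sides with bounded kernels has a kernel bounded by a
constant times its $L^2$-norm. Write $T_t(s)=T_r(s)T_1(s)^jT_1(s)$ with $r\in[1,2)$.
Then \eqref{eq:gap} gives (1), and in the same way (2).

For $s=\exp v$ near $1$, let $\varrho(v)$ be the analytic perturbation of the eigenvalue
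$\varrho$, with eigenfunction $\psi_v$. By Lemma \ref{lem:Xi},
\[
 \varrho(v)\langle\Xi(s)\psi_v,\psi_v\rangle
 =\overline{\varrho(v)}\langle\Xi(s)\psi_v,\psi_v\rangle.
\]
The inner product is positive at $v=0$, because $\Xi\ge1$. So $\varrho(v)$ is real for
small $v$. By (1), $\varrho(v)\le\varrho e^{-c|v|^2}$. Hence
\[
 \log\varrho(v)=\log\varrho-\mathcal Q(v)+O(|v|^3)
\]
with $\mathcal Q$ positive definite. For $j=t+O(1)$, it follows that
$\varrho^{-j}T_1(\exp(v/\sqrt t))^j$ converges in norm to
$e^{-\mathcal Q(v)}\langle\cdot,\psi'\rangle\psi$. Composing with $T_r$ and $T_1$ as
before gives (3).
\end{proof}

\begin{thm}\label{thm:false}
For $x\in\bc$, the functions $t^{d/2}\varrho^{-t}u_x(t;b,a)$ are bounded uniformly in
$t\ge3$ and $a,b\in\bar\al$. As $t\to\infty$, they converge pointwise to a limit
$A_x(b,a)\ge0$. If $b\in\al$ and $u_x(1;\cdot,a)$ does not vanish identically on $\al$,
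then $A_x(b,a)>0$.
\end{thm}

\begin{proof}
We use Theorem \ref{thm:dec}. By Lemma \ref{lem:LLT}(2) and \eqref{eq:gj}, we have
$\varepsilon=O(\varrho_1^t)$ and $|g_j|\le C\varrho_1^j$. By Lemma \ref{lem:LLT}(1), the
$j$-th integral is
\[
 O\bigl((t-j-1)^{-d/2}\varrho^{t-j}\varrho_1^j\bigr).
\]
Since $t\le(t-j-1)(j+2)$, its product with $t^{d/2}\varrho^{-t}$ is
$O((j+2)^{d/2}(\varrho_1/\varrho)^j)$. This bound is summable in $j$. It proves
boundedness, and allows us to pass to the limit term by term.

For fixed $j$, the complement of a neighborhood of $1\in K$ contributes an exponentially
smaller amount. Near $1$, substitute $s=\exp(v/\sqrt{t-j-1})$. Parts (1) and (3) of
Lemma \ref{lem:LLT} and dominated convergence give
\[
 A_x(b,a)=\gamma\sum_{j\ge0}\varrho^{-j-1}\int_\al
 \psi'(a')^{\mathsf T}\,g_j(a',a)(1)\,\ts_x(1)^{\mathsf T}\,\psi(b)\,da'.
\]
Here $\gamma>0$ is the integral of $e^{-\mathcal Q}$ times the Haar density at $1$.
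Every term is non-negative. Since $g_0(a',a)\ge u_x(1;a',a)\ts_x$ and
$\ts_x(1)\ts_x(1)^{\mathsf T}\ne0$, the term $j=0$ is positive under the stated hypotheses.
\end{proof}

\subsection{$S$-transformations and the growth}

We now compute $\varrho$. This subsection is needed for the value of $\mathbf g$, but not
for the existence of the asymptotic dimension.

Let $\sigma\in F$ be semisimple. Conjugate it into the maximal torus of $G$, conjugating
$e$ along with it, and view it as a character of $X$. Its centralizer $G_\sigma$ is
connected; let $W_\sigma$ be its Weyl group. Let $\mathcal B_e^{G_\sigma}$ be the Springer
fiber of $e$ in $G_\sigma$, with the Springer action normalized to be trivial on $H^0$. Put
\[
 M(\sigma)=\operatorname{Ind}_{W_\sigma\ltimes X}^{\hW}
 \bigl(\sigma\otimes H^*(\mathcal B_e^{G_\sigma})\otimes\operatorname{sgn}\bigr).
\]
The definition of $\theta_s$ extends to all semisimple $s\in F$. We use three further
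known facts.
\begin{enumerate}
\item[(a)] The pull-backs under $\phi$ of the simple $J\otimes\mathbb C$-modules have,
taken together, the same composition factors as the modules $M(\sigma)$. This is
Lusztig's classification \cite[Section 4]{L4}, specialized at Hecke parameter $1$, where
the standard modules are those of Kato \cite{Ka}.
\item[(b)] The isomorphism of Theorem \ref{thm:BO}, which is constructed from central
sheaves \cite{B,BO}, is compatible with the center of $\mathbb C\hW$. Namely, for a
representation $V$ of $G$, the element $\sum_{\gamma\in X}(\dim V_\gamma)\,\gamma$ acts in
$\theta_s$ by $\tr_V(ss_0)$, where $s_0\in F$ is a fixed central element with $s_0^2=1$.
\item[(c)] Let $W_L$ be the Weyl group of a Levi factor of a parabolic subgroup $P$. The
cohomology of the Springer fiber of $e$ contains the sign representation of $W_L$ if and
only if $e$ is conjugate into the nilradical of $\operatorname{Lie}P$ \cite{BM}.
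\end{enumerate}

\begin{thm}\label{thm:growth}
We have $\varrho=e^{-\pi|h|^2/4}$.
\end{thm}

\begin{proof}
First, every simple $J\otimes\mathbb C$-module occurs in some $\mathbb C^{Y^s}$. Indeed,
$J$ is finite over the central image of the representation ring of $F$, which acts on a
simple module by evaluation at a semisimple $s\in F$. The coefficients of the
characteristic polynomial of $\xi(\cdot)$ are regular class functions on $F$. By the
Cayley--Hamilton theorem, the kernel of $\xi\mapsto\xi(s)$ acts on the module by nilpotent
operators. Being an ideal, it acts by zero, and the claim follows.

By (b), the eigenvalues of $X$ in $\theta_s$ have absolute value $1$ exactly when $s$ is
conjugate into $K$. So by (a), the $\theta_s$ with $s\in K$ and the $M(\sigma)$ with
$\sigma\in K$ have, taken together, the same composition factors. By
Lemma \ref{lem:LLT}(1), $\varrho$ is the largest spectral radius of the operators $T_1(s)$,
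$s\in K$. Proposition \ref{prop:S} now gives $\varrho=e^{-\pi\mu}$. Here $\mu$ is the least
value of $|m|^2$ such that, for some $\sigma\in K$, the space $M(\sigma)_m$ has a non-zero
$W_m$-fixed vector.

After conjugation, we may assume $\sigma=\exp(2\pi\sqrt{-1}\,m)$. Then
$\operatorname{Lie}G_\sigma$ is the sum of the eigenspaces of $\operatorname{ad}m$ with
integer eigenvalues. By (c), the condition says that $e$ is $G_\sigma$-conjugate into the
sum of those with eigenvalue at least $1$. It holds for $m=h/2$: the corresponding $\sigma$
is central in $F$, satisfies $\sigma^2=1$, and we have $[h/2,e]=e$. Thus $\mu\le|h|^2/4$.

The reverse inequality is a case of Kempf's optimality theorem \cite{Ke}, and we recall
the argument. Conjugate $m$ so that $e$ itself lies in the eigenspaces with eigenvalue at
least $1$. Choose a compact form of $G$ for which $f=e^*$. Conjugating $m$ by an element
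of its own parabolic subgroup, we may assume $m=m^*$. The eigenspaces of
$\operatorname{ad}m$ are then orthogonal, so
\[
 |m||h|\ge(m|[e,e^*])=([m,e]|e^*)\ge(e|e^*)=\tfrac12|h|^2.
\]
Hence $|m|\ge|h|/2$.
\end{proof}

\subsection{The conjecture of Kac and Wakimoto}\label{sec:KW}

We return to the notation of Section \ref{sec:char}. For affine Lie algebras at
non-critical level, the conjecture reads as follows.

\begin{conj}[{\cite[Conjecture 1]{KW88}; see also \cite[Section 2]{AvEM}}]\label{conj}
For every positive energy grading $b$ of $L(\Lambda)$, the function $Z_\Lambda(\beta,b)$
has an asymptotic behavior of the form \eqref{eq:AD}.
\end{conj}

For $\kappa\in\mathbb Q_{>0}$, write $W(\Lambda)=W_1\times\dots\times W_r$ and
$E=E_0\times E_1\times\dots\times E_r$, where $W_i$ acts irreducibly on $E_i$ and
trivially on the other factors. Let $x=(x_1,\dots,x_r)$ be as in Theorem \ref{thm:KT}.
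The cell of $x_i$ determines a neutral element $h_i$ and a centralizer $F_i$. Lengths are
measured in the metric of $E$.

Let $h_0$ be the neutral element attached to the cell of the identity in the full Weyl
group. It belongs to the regular orbit, whose centralizer $F$ is finite. Put
$\mathbf g_0=3|h_0|^2/(\rho|\delta)$. In the untwisted case $h_0=2\bar\rho$, and the
strange formula gives $\mathbf g_0=\dim\bar{\mathfrak g}$.

\begin{thm}\label{thm:main}
Conjecture \ref{conj} holds for all $\Lambda$ with $\kappa\ne0$, and $\mathbf A>0$. If
$\kappa\in\mathbb Q_{>0}$, then
\[
 \mathbf w=\dim E_0+\sum_{i=1}^r\dim F_i,\qquad
 \mathbf g=\mathbf g_0-\frac3\kappa\sum_{i=1}^r|h_i|^2.
\]
In particular, these do not depend on the grading. If $\kappa\notin\mathbb Q_{>0}$, then
$\mathbf w\in n+2\mathbb Z_{\ge0}$ and $\mathbf g=\mathbf g_0$.
\end{thm}

\begin{proof}
Let $b_0$ be a positive energy grading. Let $\Delta_0$ be the finite, possibly empty, set
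of positive roots vanishing at $b_0$. Let $W_{b_0}$ be the group generated by their
reflections, and put $\mathsf p(b)=\prod_{\alpha\in\Delta_0}(\alpha|b)$. The module
$L(\Lambda)$ is a quotient of a parabolic Verma module, so $Z_\Lambda(\beta,\cdot)$ is
continuous at $b_0$. Also $W_{b_0}\subset W(\Lambda)$, and the numerator in
Theorem \ref{thm:KT} is anti-invariant under $W_{b_0}$.

Suppose first that $\kappa\in\mathbb Q_{>0}$. The components $a_i$ of $a$ lie in the closed
fundamental alcoves of the $W_i$. Put
\[
 U(t,b)=\prod_{i=1}^ru_{x_i}(t;b_i,a_i),\qquad
 d=\sum_{i=1}^r\dim F_i,\qquad\mu=\frac14\sum_{i=1}^r|h_i|^2.
\]
By \eqref{eq:num} and \eqref{eq:ux},
\begin{equation}\label{eq:RZ}
 R(\beta,b)Z_\Lambda(\beta,b)=C\,e^{\pi q(b)/t}\,t^{(n-\dim E_0)/2}\,U(t,b),
\end{equation}
where $C>0$ and $q(b)=\sum_{i\ge1}|b_i-x_ia_i|^2$. The left side is positive on the open
alcove, so no factor $u_{x_i}(1;\cdot,a_i)$ vanishes identically. By
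Theorems \ref{thm:false} and \ref{thm:growth}, the function
\[
 \widetilde U(t,b)=t^{d/2}e^{\pi\mu t}U(t,b)
\]
is bounded and converges as $t\to\infty$ on the closed fundamental alcove of $\mathfrak g$.
Its limit $A(b)$ is positive on the open alcove.

We claim that $(\widetilde U/\mathsf p)(t,b_0)$ has a positive limit. Near $b_0$, the closed
alcove is a fundamental domain for $W_{b_0}$. By anti-invariance, boundedness and
convergence therefore hold on a full neighborhood of $b_0$. The function $U$ satisfies
$4\pi\partial_tU=\Delta U$. Interior estimates for the heat equation show that
$\widetilde U$ converges together with all its derivatives, and that
$\Delta A=-4\pi^2\mu A$.

Thus $A$ is real-analytic. Its lowest non-zero Taylor term $P$ at $b_0$ is harmonic,
anti-invariant, and non-negative on the chamber where the roots of $\Delta_0$ are positive.
So $P$ is divisible by $\mathsf p$, and $P\mathsf p\ge0$ everywhere. The polynomial
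$\mathsf p$ is also harmonic, and harmonic polynomials of different degrees are orthogonal
on a sphere. Hence $P$ is a positive multiple of $\mathsf p$. Finally,
$(\widetilde U/\mathsf p)(t,b_0)$ is a fixed linear combination of derivatives of
$\widetilde U$ at $b_0$. The claim follows.

Divide \eqref{eq:RZ} by $\mathsf p$, let $b\to b_0$, and substitute $t=1/\kappa\beta$. We get
\begin{equation}\label{eq:N}
 (R/\mathsf p)(\beta,b_0)\,Z_\Lambda(\beta,b_0)\sim
 C'\beta^{(d+\dim E_0-n)/2}e^{-\pi\mu/\kappa\beta},\qquad C'>0.
\end{equation}
For $\Lambda=0$ we have $Z_0=1$ and $x=1$, and this becomes
\begin{equation}\label{eq:R}
 (R/\mathsf p)(\beta,b_0)\sim C''\beta^{-n/2}e^{-\pi\mathbf g_0/12\beta},\qquad C''>0.
\end{equation}
The quotient of \eqref{eq:N} by \eqref{eq:R} gives the assertion.

Suppose now that $\kappa\notin\mathbb Q_{>0}$. Then
$RZ_\Lambda=\sum_yf(y)e^{-2\pi\beta(x\nu-y\nu|b)}$ is a finite sum, which vanishes on the
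zero set of $\mathsf p$. So $(R/\mathsf p)(\beta,b_0)Z_\Lambda(\beta,b_0)$ is an entire
function of $\beta$, positive for $\beta>0$. It is therefore asymptotic to $C'\beta^j$ with
$C'>0$ and $j\in\mathbb Z_{\ge0}$. Dividing by \eqref{eq:R} finishes the proof.
\end{proof}

Taking $b=\Lambda_0$ gives the statement for vertex algebras, in the terminology of
\cite{AvEM}.

\begin{cor}
For every $k\ne-h^\vee$, the simple affine vertex algebra $L_k(\bar{\mathfrak g})$ and all
its simple ordinary modules admit an asymptotic datum.
\end{cor}

\subsection{Examples}

\begin{ex}
For a principal admissible weight with $\kappa=p/q$, we have $x=1$, $\dim E_0=0$ and
$h_1=2\bar\rho/q$. Hence $\mathbf w=0$ and
$\mathbf g=\dim\bar{\mathfrak g}-12|\bar\rho|^2/pq$. This recovers the formula of \cite{KW88}.
\end{ex}

\begin{ex}
For $L_{-2}(D_4)$, we have $\kappa=4$ and $x=s_0s_2$, which lies in the subregular cell.
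The orbit has Jordan type $(5,3)$, so $F$ is finite and $h=(4,2,2,0)$. We obtain
$\mathbf w=0$ and $\mathbf g=28-18=10$. This agrees with the character
$E_4'/240\eta^{10}$ found in \cite{AK}.
\end{ex}

\begin{ex}
Let $\bar{\mathfrak g}=\mathfrak{sl}_N$, let $S$ be a proper subset of the affine Dynkin
diagram, and put $\Lambda=-\sum_{i\in S}\Lambda_i$. Then $\kappa=N-|S|$, and $x$ is the
longest element of the parabolic subgroup generated by $S$. This subgroup is a product of
symmetric groups, whose degrees form a partition of $N$. The orbit of the cell of $x$ has
the transposed partition $(p_1,p_2,\dots)$ as its Jordan type. If $m_j$ parts of the latter
are equal to $j$, then
\[
 \mathbf w=\sum_jm_j^2-1,\qquad
 \mathbf g=N^2-1-\frac1{N-|S|}\sum_i(p_i^3-p_i).
\]
For $S=\{0\}$ and $N\ge3$, the module is $L_{-1}(\mathfrak{sl}_N)$. Its numerator is a theta
sum over half of a lattice \cite{KW18}, that is, a false theta function in the classical
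sense. We find $\mathbf w=1$ and $\mathbf g=2N-1$.
\end{ex}

\begin{thebibliography}{99}
\bibitem{AvEM} T.~Arakawa, J.~van Ekeren and A.~Moreau, \emph{Singularities of nilpotent
Slodowy slices and collapsing levels of $W$-algebras}, arXiv:2102.13462.
\bibitem{AK} T.~Arakawa and K.~Kawasetsu, \emph{Quasi-lisse vertex algebras and modular
linear differential equations}, Progr. Math. 326 (2018).
\bibitem{B} R.~Bezrukavnikov, \emph{On tensor categories attached to cells in affine Weyl
groups}, Adv. Stud. Pure Math. 40 (2004).
\bibitem{BKK} R.~Bezrukavnikov, V.~Kac and V.~Krylov, arXiv:2209.08865.
\bibitem{BO} R.~Bezrukavnikov and V.~Ostrik, \emph{On tensor categories attached to cells in
affine Weyl groups II}, Adv. Stud. Pure Math. 40 (2004).
\bibitem{Bi} P.~Biane, \emph{Quantum random walk on the dual of $SU(n)$}, Probab. Theory
Related Fields 89 (1991).
\bibitem{BM} W.~Borho and R.~MacPherson, \emph{Partial resolutions of nilpotent varieties},
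Ast\'erisque 101--102 (1983).
\bibitem{BN} K.~Bringmann and C.~Nazaroglu, \emph{A framework for modular properties of false
theta functions}, Res. Math. Sci. 6 (2019).
\bibitem{GH} Y.~Guivarc'h and J.~Hardy, \emph{Th\'eor\`emes limites pour une classe de
cha\^ines de Markov et applications aux diff\'eomorphismes d'Anosov}, Ann. Inst.
H. Poincar\'e Probab. Statist. 24 (1988).
\bibitem{KP} V.~Kac and D.~Peterson, \emph{Infinite-dimensional Lie algebras, theta functions
and modular forms}, Adv. Math. 53 (1984).
\bibitem{KW88} V.~Kac and M.~Wakimoto, \emph{Modular invariant representations of
infinite-dimensional Lie algebras and superalgebras}, Proc. Natl. Acad. Sci. USA 85 (1988).
\bibitem{KW18} V.~Kac and M.~Wakimoto, \emph{On characters of irreducible highest weight
modules of negative integer level over affine Lie algebras}, Progr. Math. 326 (2018).
\bibitem{KT} M.~Kashiwara and T.~Tanisaki, \emph{Characters of irreducible modules with
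non-critical highest weights over affine Lie algebras}, in Representations and Quantizations
(Shanghai, 1998), 2000.
\bibitem{Ka} S.~Kato, \emph{A realization of irreducible representations of affine Weyl
groups}, Indag. Math. 45 (1983).
\bibitem{Ke} G.~Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978).
\bibitem{KM} T.~Kildetoft and V.~Mazorchuk, \emph{Special modules over positively based
algebras}, Doc. Math. 21 (2016).
\bibitem{L2} G.~Lusztig, \emph{Cells in affine Weyl groups II}, J. Algebra 109 (1987).
\bibitem{L4} G.~Lusztig, \emph{Cells in affine Weyl groups IV}, J. Fac. Sci. Univ. Tokyo
Sect. IA Math. 36 (1989).
\bibitem{L03} G.~Lusztig, \emph{Hecke algebras with unequal parameters}, CRM Monograph
Series 18, 2003.
\bibitem{MT} T.~Matsusaka and Y.~Terashima, \emph{Modular transformations of homological
blocks for Seifert fibered homology $3$-spheres}, arXiv:2112.06210.
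\bibitem{Sch} H.~H.~Schaefer, \emph{Banach lattices and positive operators}, Springer, 1974.
\end{thebibliography}

\end{document}
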